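\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}
\usepackage{hyperref}

\newcommand{\UU}{\mathbb{U}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\RV}{\mathrm{RV}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\bq}{\mathbf{q}}
\DeclareMathOperator{\rv}{rv}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\mC}{mC}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
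\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title[Isometric motivic integration]{Isometric motivic integration and Lipschitz--Killing curvatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the definable sets of an algebraically closed valued field of residue characteristic zero up to piecewise isometry. This metric form of the isomorphism theorem of Hrushovski and Kazhdan describes all additive isometry invariants. We then attach to each bounded semialgebraic set over $k(\!(t)\!)$ an integer-valued curvature measure on the space of polyradii. It gives a Weyl formula for the volume of tubes modified by the Euler characteristic. It also gives Lipschitz--Killing curvatures $\Lambda_i$, which run from the Euler characteristic to the Hirzebruch genus of the motivic volume and depend only on the inner metric. The problem of finding such invariants was raised by Comte and Halupczok.
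\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Motivic integration provides two kinds of additive invariants of definable sets in valued fields. Euler characteristics are preserved by all definable bijections, and volumes by those whose Jacobian has norm one. Neither sees the metric. The first aim of this article is to determine the additive invariants that are only required to be preserved by isometries. The second is to find among them the counterparts of the Lipschitz--Killing curvatures, together with a tube formula.

We first recall the real situation. For a compact subanalytic set $X\subseteq\RR^n$, the modified volume of the $\varepsilon$-tube around $X$ is a polynomial
\begin{equation}\label{eq.real}
\int_{\RR^n}\chi(X\cap B(x,\varepsilon))\dd x=\sum_{i=0}^n\alpha_{n-i}\,\Lambda_i(X)\,\varepsilon^{n-i},
\end{equation}
with universal constants $\alpha_j$ (see \cite{Wey,Fu}). The curvature $\Lambda_i$ is additive and homogeneous of degree $i$. One has $\Lambda_0=\chi$, and $\Lambda_{\dim X}$ is the volume. On a rectangular box, $\Lambda_i$ is the $i$th elementary symmetric function $e_i$ of the side lengths \cite{KR}. Weyl proved that the curvatures of a submanifold depend only on its Riemannian metric. Finally, up to constants, they are the Crofton integrals
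\begin{equation}\label{eq.crofton}
\int\chi(X\cap P)\dd P
\end{equation}
over affine subspaces $P$ of codimension $i$. Hadwiger's theorem and Hilbert's third problem concern the wider question of describing all additive isometry invariants.

Comte and Halupczok \cite{CH} ask for a nonarchimedean version of this picture. They suggest inserting the Euler characteristic of Hrushovski and Kazhdan \cite{HK} in \eqref{eq.real} and \eqref{eq.crofton}, and report that attempts to relate the two have failed. They construct non-additive Vitushkin invariants instead, and obtain an inequality. There is a real obstruction here. The modified tube volume of a disc is not a polynomial, and two sets can have the same modified tube volumes and different Crofton integrals (Proposition~\ref{p.nogo}). We keep the tubes and Weyl's principle, and give up \eqref{eq.crofton}.

Call two definable sets \emph{congruent} if there is a definable bijection between them that preserves the lengths of tangent vectors. Equivalently, they can be cut into isometric pieces indexed by the leading term sort $\RV$. Our first main result, Theorem~\ref{t.main}, classifies definable sets up to congruence. Every set is congruent to a family of open polydiscs indexed by $\RV$. Each polydisc carries two data: its radii, and a flag recording which parameters are visible at which scale. Two families are congruent if and only if they are related by bijections preserving these data and by one elementary operation, cutting a disc at its centre. The theorem of \cite{HK} (see also \cite{Yin,SV}) is the corresponding statement without the metric. Its proof integrates one variable at a time in a fixed order, which distorts distances. We integrate instead along a direction that is longest for all polydiscs in a given ball. Such a direction is supplied by Halupczok's t-stratifications \cite{Hal}. That stratifications should interact with the theorem of \cite{HK} is suggested in \cite{SV}.

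Our second main result, Theorem~\ref{t.kappa}, concerns bounded semialgebraic sets $X$ over $k(\!(t)\!)$. It associates with $X$ a canonical integer combination of polydiscs, in general infinite. Formally, this is a $\ZZ$-valued measure $\kappa_X$ on the space of polyradii $\rho=(\rho_1\ge\rho_2\ge\cdots)$. It is additive, multiplicative and invariant under congruence. By Theorem~\ref{t.weyl}, the modified volume of the tube of radius $r$ in $n$-space is
\begin{equation}\label{eq.max}
\int\prod_{i=1}^n\max(\rho_i,r)\dd\kappa_X(\rho).
\end{equation}
Thus polynomiality fails only because radii combine by maximum rather than by addition. Addition is restored by deforming the motivic measure so that a disc of radius $\rho$ has mass $\rho+\varepsilon$. The modified volumes of thin tubes then converge to the Steiner polynomial
\begin{equation}\label{eq.plus}
\int\prod_{i=1}^n(\rho_i+\varepsilon)\dd\kappa_X(\rho)=\sum_{i=0}^n\Lambda_i(X)\,\varepsilon^{n-i}.
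\end{equation}
Its coefficients have the counterparts of all the properties recalled above, except \eqref{eq.crofton}; see Theorem~\ref{t.LK}.

The deformation gives the class of the affine line a different value at each scale. To make sense of this, we construct in the appendix an additive Hirzebruch genus for towers of varieties, with one variable for each floor. Consequently, tube volumes and curvatures are obtained in the Hirzebruch realization, and not in the Grothendieck ring of varieties itself. Theorem~\ref{t.main} involves no realization.

Our tilings are a variant of cell decomposition with Lipschitz centres \cite{CCL,CHR}, and their radii are analogous to the inner rates of complex surfaces \cite{BNP}. Nonarchimedean Crofton and kinematic formulas for top-dimensional volumes are proved in \cite{CH,BKL}. Over local fields, Alesker studies a representation-theoretic analogue of the space of valuations (see \cite{Ale}).

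\section{Setting and definable sets}\label{s.setting}

\begin{notn}
We fix a sufficiently saturated algebraically closed valued field $\UU$ of residue characteristic $0$, with valuation ring $\cO$ and maximal ideal $\mathfrak m$, and a small subfield $F$. The valuation is written multiplicatively, and $\UU^n$ carries the maximum norm. We write $\rv\colon\UU\to\RV=\UU^\times/(1+\mathfrak m)\cup\{0\}$ for the leading term map.

\emph{Definable} means definable over $F$ in the language of valued fields. \emph{$\RV$-definable} allows additional parameters from $\RV$. A \emph{figure} is a definable subset of $\UU^n\times\RV^m$ with finite fibres over $\UU^n$. Distances, dimension and boundedness refer to the coordinates in $\UU^n$. The figures with $m=0$ are the semialgebraic sets, that is, the Boolean combinations of sets $\{|f|\le|g|\}$ with $f,g\in F[x]$.
\end{notn}

We use the following standard consequences of quantifier elimination; see \cite[Sections 3--6]{HK} and \cite{CHR}. They hold over every base field.

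\begin{enumerate}[(F1)]
\item If $P\subseteq\UU^n\times\RV^m$ is definable, the fibre $P_x$ depends only on finitely many $\rv(h(x))$ with $h\in F[x]$. A definable subset of $\RV^m$ is definable over $\rv(F)$.
\item The union of a definable family, indexed by $\RV^m$, of sets of dimension at most $d$ has dimension at most $d$. A definable map with finite fibres becomes injective after adjoining a definable map to some $\RV^m$.
\item An $\RV$-definable point is algebraic over $F$. An $\RV$-definable closed disc contains a point algebraic over $F$, and so does $\rv^{-1}(\eta)$ for $\eta\in\acl(F)$. By taking a barycentre, one finds such a point which is definable over $F$ and the disc.
\item Algebraic closure has the exchange property on $\RV$. If a tuple $\xi$ from $\RV$ is independent over $F$, then $\rv^{-1}(\xi)$ has no proper non-empty $\RV$-definable subset, and $\rv(F(y))\subseteq\dcl(F,\xi)$ for $y\in\rv^{-1}(\xi)$.
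\end{enumerate}

A map $\Phi$ is a \emph{risometry} if $|\Phi(x)-\Phi(x')-(x-x')|<|x-x'|$ for $x\ne x'$. The next fact holds in spherically complete models, hence for objects definable with parameters in all models.

\begin{enumerate}[(F1)]\setcounter{enumi}{4}
\item A definable chain of discs has non-empty intersection. A definable risometry of a ball into itself is onto.
\end{enumerate}

We also need two deeper results.

\begin{thm}[{Jacobian property, \cite[Theorem 5.4.10]{CHR}}]\label{t.jac}
Let $g\colon\UU^d\to\UU$ be definable. There is a definable map $\UU^d\to\RV^m$ such that, on each fibre of dimension $d$, either $g$ is constant or there is a linear form $A$ with
$|g(y)-g(y')-A(y-y')|<\|A\|\,|y-y'|$ for $y\neq y'$. The same holds uniformly in parameters from $\RV$.
\end{thm}

\begin{thm}[{t-stratifications, \cite[Section 4]{Hal}}]\label{t.strat}
Let $\tau\colon\UU^n\to\RV^m$ be definable. There is a definable partition $S_0,\dots,S_n$ of $\UU^n$, with $\dim S_j\le j$, having the following property. Let $B$ be an open or closed ball disjoint from $S_{<j}=S_0\cup\dots\cup S_{j-1}$. Then there are a risometry $\Phi\colon B\to B$, definable with parameters, and a $j$-dimensional subspace $V\subseteq\UU^n$, such that $\Phi$ maps each $S_i\cap B$ and each fibre of $\tau|_B$ to the intersection of $B$ with a union of cosets of $V$.
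\end{thm}

\begin{defn}\label{d.cong}
A definable bijection $f\colon X\to Y$ between figures is a \emph{congruence} if it preserves distances on each fibre of some definable map $X\to\RV^m$. Congruence classes form a semiring $K_+^{\mathrm{iso}}(F)$ under disjoint union and product.
\end{defn}

In particular, definable isometries are congruences. An infinitesimal description is given in Lemma~\ref{l.der}.

\section{Boxes and tilings}\label{s.tilings}

\begin{defn}\label{d.box}
An open disc is \emph{standard} if it contains $0$ or is a fibre of $\rv$. Its \emph{label} is $0$ in the first case and the value of $\rv$ in the second. A \emph{box of rank $d$} is a product $Q=Q_1\times\dots\times Q_d$ of standard discs. If these have radii $\rho_i$ and labels $u_i$, the \emph{flag} of $Q$ is the family
\[
\cA_r(Q)=\RV\cap\acl\bigl(F,(u_i)_{\rho_i\ge r}\bigr),\qquad r\in|\UU^\times|.
\]
A \emph{pattern} is a definable family $(Q_w)_{w\in W}$ of boxes of bounded rank, with $W\subseteq\RV^m$, such that $w$ is algebraic over $F$ and the labels of $Q_w$. Its \emph{realization} is the figure $\cB(W)=\{(y,w);\ y\in Q_w\}$, where shorter tuples $y$ are padded with zeros.
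\end{defn}

\begin{lem}\label{l.box}
Let $Q,Q'$ be boxes with the same radii up to order, definable over $F$ and a tuple $w$ from $\RV$. There is an $(F,w)$-definable isometry of $Q$ onto $Q'$ if and only if $Q$ and $Q'$ have the same flag.
\end{lem}

\begin{proof}
Let $\xi$ be independent and $h\colon\rv^{-1}(\xi)\to\UU^\times$ be $\RV$-definable. Then $\rv\circ h$ is constant by (F4), and
\begin{equation}\label{eq.schwarz}
|h(y)-h(y')|\le|h(y)|\max_i|y_i-y'_i|/|y_i|.
\end{equation}
Indeed, fix all coordinates but $y_i$ and add them to $F$. By (F4) and Theorem~\ref{t.jac}, $h$ multiplies all distances in $\rv^{-1}(\xi_i)$ by one constant $\lambda$. Its image lies in a fibre of $\rv$, so $\lambda|y_i|\le|h(y)|$.

Call a box \emph{reduced} if its non-zero labels are independent. Choose a set $I$ of indices such that $(u_i)_{i\in I,\,\rho_i\ge r}$ is a basis of $\cA_r(Q)$ for every $r$. Let $j\notin I$ with $u_j\neq0$. By (F3) and (F4) there is a $Q_j$-valued function $h_j$ of $(y_i)_{i\in I,\,\rho_i\ge\rho_j}$, definable over $F$ and the labels. It is $1$-Lipschitz by \eqref{eq.schwarz}. Replacing each such $y_j$ by $y_j-h_j$ is thus an isometry onto a reduced box with the same flag. So we may assume that $Q$ and $Q'$ are reduced.

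Suppose the flags agree. Then $Q$ and $Q'$ have equally many non-zero labels of each radius. After permuting coordinates, $Q=\rv^{-1}(\xi)\times Q_0$ and $Q'=\rv^{-1}(\xi')\times Q_0$, with $|\xi_i|=|\xi'_i|=\rho_i$. As above, there is an $(F,w)$-definable $1$-Lipschitz map $h\colon\rv^{-1}(\xi)\to\rv^{-1}(\xi')$ whose $i$th component depends only on the $y_j$ with $\rho_j\ge\rho_i$. It is onto by (F4). Put $y'=h(y)$. Counting transcendence degrees shows that $y_i$ is algebraic over $F((y'_j)_{\rho_j\ge\rho_i})$. By (F2), it is an $\RV$-definable function $h'_i$ of these $y'_j$. Then $h'\circ h$ is the identity by (F4), and $h'$ is $1$-Lipschitz by \eqref{eq.schwarz}. Hence $h$ is an isometry.

Conversely, let $f\colon Q\to Q'$ be an $(F,w)$-definable isometry. Write $Q=\rv^{-1}(\xi)\times Q_0$ with $0\in Q_0$, and suppose that $\rho'_j\ge r$ and $u'_j\notin\cA_r(Q)$. Restrict $f_j$ to $\rv^{-1}(\xi)\times\{0\}$. By (F3) and (F4), $u'_j$ is algebraic over $F$ and $\xi$. So there is an $i$ with $\rho_i<r$ such that $u'_j$ is not algebraic over $F$ and the other entries of $\xi$. Fix the other coordinates and add them to $F$. By (F4), $f_j$ maps $Q_i$ onto $Q'_j$. This is impossible since $\rho_i<\rho'_j$. Thus $\cA_r(Q')\subseteq\cA_r(Q)$, and we conclude by symmetry.
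\end{proof}

\begin{defn}\label{d.tiling}
A \emph{chart} is a map $\phi\colon Q\to\UU^n$ on a box for which there is a norm-preserving linear map $A$ with
\[
|\phi(y)-\phi(y')-A(y-y')|<|y-y'|\qquad(y\ne y').
\]
A \emph{tiling} of a figure $X$ is a definable partition $(P_w)_{w\in W}$, with $W\subseteq\RV^m$, together with a definable family of bijective charts $\phi_w\colon Q_w\to P_w$. The $\RV$-coordinates of $X$ are required to be constant on each \emph{tile} $P_w$.
\end{defn}

\begin{rem}\label{r.pattern}
The boxes of a tiling form a pattern. Indeed, all boxes with given labels have a common point $y$, and the corresponding points $\phi_w(y)$ are distinct, hence finite in number by (F2). Since charts are isometries, $X$ is congruent to $\cB(W)$.
\end{rem}

\begin{prop}\label{p.exist}
For every figure $X$ and every definable $\tau\colon X\to\RV^m$, there is a tiling of $X$ such that $\tau$ is constant on each tile.
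\end{prop}

\begin{proof}
By (F1) we may assume $X\subseteq\UU^n$. We argue by induction on $d=\dim X$, the case $d=0$ being (F2).

\medskip
{\bf Step 1.} We treat $X=\UU^d$. Adjoin the $\rv(x_i)$ to $\tau$ and apply Theorem~\ref{t.strat}; then $0\in S_0$. The set $S_{<d}$ is tiled by induction.

Let $B$ be a ball disjoint from $S_{<j}$. Then $\Phi(S_j\cap B)$ is cut out by finitely many cosets of $V$. Let $\pi$ be a projection to $j$ of the coordinates which preserves norms on $V$. By (F5), $S_j\cap B$ is a finite disjoint union of graphs of $1$-Lipschitz maps on $\pi(B)$.

For $x\in S_d$, let $r$ be the distance from $x$ to $S_{<d}$, and let $j<d$ be minimal such that $S_j$ is at distance $r$. The preceding description, on a ball of radius slightly larger than $r$, shows that this distance is attained. So $r>0$, and $\tau$ is constant on the open ball of radius $r$ around $x$. Let $\bar B$ be the corresponding closed ball. Choose the first projection $\pi$ to $j$ coordinates such that the barycentre $b(z)$ of $S_j\cap\bar B\cap\pi^{-1}(z)$ is defined and $1$-Lipschitz on $\pi(\bar B)$. Let $\nu$ be the first basis vector in $\ker\pi$. These choices depend only on $\bar B$.

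The \emph{segments} $\{x+\lambda\nu;\ |\lambda|<r\}$ partition $S_d$. The \emph{foot} of a segment is the point $p$ of its line with the same $\nu$-coordinate as $b(\pi(x))$. Since $p\in\bar B$, the segment is $p+\Delta\nu$ for a standard disc $\Delta$. For the segments in a given line, the foot is a locally constant function of $x$, so it takes finitely many values. Thus the set $C$ of feet has dimension less than $d$.

By (F1) and induction, we can tile $C$ so that, on each tile $T$, the following set is independent of $p\in T$: the set of triples $(\nu,\Delta,\eta)$ such that $p+\Delta\nu$ is a segment with foot $p$ on which $\tau=\eta$. The resulting sets $T+\Delta\nu$ partition $S_d$. They are indexed by $T$, $\nu$ and the label of $\Delta$. Two nearby points of $T$ are feet for the same ball $\bar B$, so their $\nu$-coordinates are given by one $1$-Lipschitz function of the other coordinates. Hence, if $A$ is the linear part of the chart $\phi$ of $T$, the reduction of $\nu$ is not in the image of the reduction of $A$. So $(y,\lambda)\mapsto\phi(y)+\lambda\nu$ is a chart.

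\medskip
{\bf Step 2.} Let $X$ be arbitrary. Up to a set of smaller dimension and a finite partition, $X$ is open in a smooth variety, and some projection to $d$ coordinates has finite fibres and preserves the norms of tangent vectors. By (F2), $X$ is the disjoint union of the graphs of maps $g_\sigma$, indexed by $\sigma\in\RV^{m'}$, with $\tau$ constant on each graph. By (F1) and Step~1, we can tile $\UU^d$ compatibly with the domains of the $g_\sigma$ and with the maps given by Theorem~\ref{t.jac} for their components. On a tile of rank $d$, the linear parts have norm at most $1$, because the derivatives do. Such tiles therefore lift to tiles of $X$. The rest of $X$ has dimension less than $d$ by (F2).
\end{proof}

\begin{lem}\label{l.der}
A definable bijection $f\colon X\to Y$ is a congruence if and only if $|D(f(x))|=|D(x)|$ for all $x\in X$ and all $F$-derivations $D$ of $\UU$.
\end{lem}

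\begin{proof}
Let $p=(x,f(x))$ and let $Z$ be its Zariski closure over $F$. Then $Z$ is smooth at $p$, and the vectors $D(p)$ fill $T_pZ$. By (F1), an $\RV$-definable set containing $p$ contains a neighbourhood of $p$ in $Z$. Since tangent directions are limits of secant directions, the condition is necessary.

Conversely, tile the graph of $f$. Consider a tile of rank $d$ with linear part $A$, and a point $p$ on it of transcendence degree $d$. The reduction of $T_pZ$ is contained in the image of the reduction of $A$, hence equals it. By hypothesis, both projections are injective on this space. They therefore preserve distances on the tile.
\end{proof}

\section{The isometric Grothendieck semiring}\label{s.main}

\begin{defn}\label{d.equiv}
An \emph{isomorphism} of patterns is a definable bijection $w\mapsto w'$ such that $Q_w$ and $Q'_{w'}$ have the same radii, up to order, and the same flag. A \emph{cut} acts on a definable set of boxes whose $i$th factor contains $0$. It replaces this factor by the fibres of $\rv$ that it contains, and deletes it for the fibre $\{0\}$. Two patterns are \emph{equivalent} if they are joined by a finite chain of isomorphisms, cuts and inverses of cuts. Equivalence classes form a semiring $K_+^{\mathrm{pat}}(F)$.
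\end{defn}

These notions refer only to $\RV$ and its value group.

\begin{thm}[Isometric integration]\label{t.main}
The map $W\mapsto\cB(W)$ induces an isomorphism of semirings
\[
K_+^{\mathrm{pat}}(F)\xrightarrow{\ \sim\ }K_+^{\mathrm{iso}}(F).
\]
Its inverse sends a figure to the pattern of any of its tilings. In particular, the additive congruence invariants of figures are exactly the additive invariants of patterns that are preserved by isomorphisms and cuts.
\end{thm}

We first adapt a tiling to a finite set. The \emph{size} of a tile of positive rank is its largest radius. A finite definable set $S\subseteq\UU^n$ \emph{anchors} a tiling if it contains the tiles of rank $0$, and if each tile of size $\rho$ is at distance at most $\rho$ from a point of $S$. Such sets exist by (F3) and compactness.

\begin{lem}\label{l.restrict}
Let $S$ anchor a tiling. Consider the points of the figure lying over $S$, and the non-empty sets $P\cap B$, where $P$ is a tile and $B$ is a maximal ball disjoint from $S$. They form a tiling in which the size of $P\cap B$ is the radius of $B$. Its pattern is equivalent to the original one. If all original radii are at most $R$, so are all radii in the chain.
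\end{lem}

\begin{proof}
For a tile $P$ of size $\rho$, let $S_P$ be the part of $S$ in the open ball of radius $\rho$ containing $P$. If $S_P$ is empty, this ball is a maximal ball disjoint from $S$, and we leave $P$ unchanged. We argue by induction on the largest cardinality of $S_P$.

Suppose $S_P\ne\emptyset$, and let $\phi\colon Q\to P$ be the chart. Put
\[
r(y)=\max_{s\in S_P}|\phi(y)-s|<\rho .
\]
The non-empty sublevel sets of $r$ form a chain of polydiscs. By (F5), $r$ attains its minimum $\delta$ at some $y^*$, and then $r(y)=\max(\delta,|y-y^*|)$. If $\rho_i>\delta$, the closed disc of radius $\delta$ around $y_i^*$ is $\RV$-definable. By (F3), we may take $y^*_i$ algebraic over $F$ and definable from the index of $P$. In particular the label of $Q_i$ is algebraic over $F$. Translating these coordinates by $y_i^*$ is therefore an isomorphism of patterns, and we may assume that
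\[
r(y)=\max\bigl(\delta,\max_{\rho_i>\delta}|y_i|\bigr).
\]

Partition $Q$ by the open balls of radius $r(y)$ around $y$, reading $\{y\}$ if $r(y)=0$. The parts are boxes, since $|y_i|\le r(y)$ whenever $\rho_i>r(y)$. This gives a new tiling. Cutting all factors containing $0$ turns the old and the new pattern into the same one, whose boxes are the fibres of $\rv$ in the old boxes. The new tiling is anchored by $S$. Each new tile is the intersection of $P$ with an open ball that misses some point of $S_P$, or is a point over $S$. So the induction hypothesis applies.
\end{proof}

\begin{prop}\label{p.unique}
Any two tilings of a figure $X$ have equivalent patterns. If all their radii are at most $R$, the chain can be chosen with all radii at most $R$.
\end{prop}

\begin{proof}
We argue by induction on $\dim X$, for all base fields at once. In dimension $0$, both index sets are in definable bijection with $X$.

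\medskip
{\bf Step 1.} We find a common long direction. By (F1), there is a definable $\tau\colon\UU^n\to\RV^m$ such that $\tau(x)$ determines which tiles of the two tilings have a point over $x$. Choose $S$ anchoring both tilings and containing the stratum $S_0$ given by Theorem~\ref{t.strat}. Apply Lemma~\ref{l.restrict} to both tilings. Their tiles of rank $0$ now agree, and we discard them.

Let $B$ be a maximal ball disjoint from $S$, of radius $r$. Theorem~\ref{t.strat} gives a vector $v$ of norm $1$ with the following property. If $P$ is a tile in $B$ of either tiling, $x\in P$ and $0<|\lambda|<r$, then some $x'\in P$ satisfies $|x'-x-\lambda v|<|\lambda|$. Take $|\lambda|$ larger than all radii of $P$ that are smaller than $r$. Let $A_1,\dots,A_d$ be the columns of the linear part of the chart of $P$. We see that the reduction of $v$ is a linear combination of the reductions of those $A_j$ with $\rho_j=r$.

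\medskip
{\bf Step 2.} We choose a common first coordinate. Let $s$ be the barycentre of the points of $S$ at distance $r$ from $B$. It takes finitely many values as $B$ varies. Consider the forms $\sum_ia^ix_i$ for $a=1,\dots,2n-1$. At most $n-1$ of them vanish on a given non-zero residual vector. We can thus choose one of them, $\ell$, definably in $B$, such that:
\begin{enumerate}[(i)]
\item each tile in $B$ has an index $j$ with $\rho_j=r$ and $|\ell(A_j)|=1$;
\item $|\ell(x-s)|=r$ on $B$, unless $s\in B$.
\end{enumerate}
Then $\Delta=\ell(B-s)$ is a standard disc of radius $r$. It contains $0$ for only finitely many $B$. So the triples $z=(\ell,s,\Delta)$ can be coded by a definable set $Z\subseteq\RV^{m'}$, and $z$ is algebraic over $F$ and the label of $\Delta$.

For a chart $\phi\colon Q\to P$ in $B$, take the least $j$ as in (i). The map
\[
\psi(y)=\bigl(\ell(\phi(y)-s),(y_i)_{i\ne j}\bigr)
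\]
is a chart. By (F5), applied in the variable $y_j$, its image is $\Delta\times\prod_{i\ne j}Q_i$. Replace $\phi$ by $\phi\circ\psi^{-1}$. By Lemma~\ref{l.box}, this changes the pattern by an isomorphism. Both patterns $W,W'$ now map to $Z$, and each box over $z$ has first factor $\Delta$, with coordinate $\ell(x-s)$.

\medskip
{\bf Step 3.} We apply the induction hypothesis to slices. Fix $z\in Z$. If the label of $\Delta$ is algebraic over $F$, choose $c\in\Delta$ definable over $F$ and $z$, by (F3). Otherwise choose any $c\in\Delta$. In both cases the field $F_z=F(s,c)$ defines $z$ and satisfies
\begin{equation}\label{eq.descent}
\rv(F_z)\subseteq\dcl(F,z),
\end{equation}
by (F4) in the second case. Delete the factor $\Delta$ from the boxes over $z$. The resulting families $W_z$ and $W'_z$ are the patterns of two tilings of one figure over $F_z$. This figure consists of the points of $X$ whose ball has triple $z$ and which satisfy $\ell(x-s)=c$. Its dimension is less than $\dim X$. By induction, $W_z$ and $W'_z$ are joined by a chain over $F_z$ with all radii at most $r$.

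By (F1) and \eqref{eq.descent}, this chain is definable over $F$ and $z$. By compactness, after a finite partition of $Z$, it is definable uniformly in $z$, along with formulas witnessing the algebraicity conditions involved. Multiply all its boxes by $\Delta$ and take the union over $z$. This gives patterns over $F$, and cuts give cuts. For a box $Q$ in the chain and $r'\le r$, the set $\cA_{r'}(\Delta\times Q)$ over $F$ equals $\cA_{r'}(Q)$ over $F_z$. For $r'>r$ it equals $\RV\cap\acl(F)$, since all radii are at most $r$. So isomorphisms give isomorphisms, and $W$ is equivalent to $W'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Cuts do not change the congruence class of $\cB(W)$. Neither do isomorphisms, by Lemma~\ref{l.box} and compactness. So $\cB$ induces a morphism of semirings. It is onto by Proposition~\ref{p.exist} and Remark~\ref{r.pattern}.

Let $f\colon\cB(W)\to\cB(W')$ be a congruence. Tile its graph so that $f$ preserves distances on each tile. Projecting, we obtain tilings of $\cB(W)$ and $\cB(W')$ with the same pattern $W''$. These figures also have tautological tilings, with patterns $W$ and $W'$. By Proposition~\ref{p.unique}, both are equivalent to $W''$.
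\end{proof}

\section{Motivic invariants of tubes}\label{s.tubes}

From now on $F=K=k(\!(t)\!)$, where $k$ has characteristic $0$, and $|t|=\LL^{-1}$. The letter $\LL$ also denotes the class of the affine line. A point of a figure is \emph{unramified} if its coordinates lie in $k'(\!(t)\!)$ and $\rv(k'(\!(t)\!))$ for some field $k'\supseteq k$. These fields are definably closed, so definable maps preserve unramified points.

A pattern is \emph{strict} if $W\subseteq(\RV\setminus\{0\})^m$ and the labels of $Q_w$ are the first coordinates of $w$. Every pattern is equivalent to a strict one. For $\gamma\in\ZZ^m$, put
\[
W_\gamma=\{\bar w\in\Gm^m;\ \rv(t^\gamma\bar w)\in W\}.
\]

\begin{rem}\label{r.faces}
By quantifier elimination, $W$ is described by comparing the values of monomials and by the vanishing of sums of monomials of equal value. Hence there is a finite arrangement of rational affine hyperplanes such that the constructible set $W_\gamma$ depends only on the face containing $\gamma$, and is stable under the one-parameter subgroups parallel to this face. In particular $\LL-1$ divides $[W_\gamma]$ unless $\gamma$ is a vertex.
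\end{rem}

The \emph{Serre invariant} of a figure $X$ over $k'(\!(t)\!)$ is
\[
\cS(X)=\sum_{\gamma\in\ZZ^m}[W_\gamma]\ \in K_0(\Var_{k'})/(\LL-1),
\]
where $W$ is any strict pattern with $\cB(W)$ in definable bijection with $X$. It is well defined, additive and multiplicative by \cite[Theorem 8.8]{HK}; see \cite[Section 7]{HL}, and \cite{LS} for its origin. It equals $1$ on closed discs $t^a\cO$, and $0$ on figures without unramified points. The integer $\chi(\cS(X))$ is the Euler characteristic that we use. After base change to $k(\!(t^{1/p})\!)$, with $p$ a common denominator of the vertices, it becomes the Euler characteristic of Hrushovski and Kazhdan.

\begin{notn}
Let $X$ be a figure lying over $(t^a\cO)^n$. For $j\ge a$, let $J_j$ be the affine space $(t^ak[\![t]\!]/t^jk[\![t]\!])^n$ over $k$. A point $b$ of the scheme $J_N$ has a representative $\tilde b=\sum_{j<N}b_jt^j$. We write $X_b$ for the part of $X$ over $\tilde b+(t^N\cO)^n$. It is a figure over $k(b)(\!(t)\!)$.
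\end{notn}

\begin{lem}\label{l.relative}
There is a variety $E\to J_N$ with $[E_b]=\cS(X_b)$ for every point $b$, whose image consists of the truncations of the unramified points of $X$. Its class $\cS_N(X)\in K_0(\Var/J_N)/(\LL-1)$ is determined by the first condition.
\end{lem}

\begin{proof}
An equality of classes at the generic point of a subvariety extends to a dense open subset. This gives uniqueness by Noetherian induction. For existence, it likewise suffices to treat a dense open subset of an integral subvariety $Z\subseteq J_N$, with generic point $b$.

Choose a bijection $X_b\to\cB(W)$ defined over $K(\tilde b)$, with $W$ strict. The parameters defining $W$, and the fact that the chosen formulas define such a bijection, depend only on finitely many $\rv(h(\tilde b))$ with $h\in K[x]$. Each $h(\tilde b)$ is a Laurent series whose coefficients are regular functions on $Z$. On a dense open subset of $Z$, the leading coefficients of the non-zero ones do not vanish. There the same formulas work at every point, with the same arrangement and with the specializations of the $W_\gamma$. Take for $E$ the disjoint union of the $W_\gamma$, spread out over this open set, with one $\gamma$ in each face that meets $\ZZ^m$.
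\end{proof}

To integrate $\cS_N(X)$ we use the following result, proved in Section~\ref{s.towers}. A \emph{tower} is a sequence of morphisms of $k$-varieties $Y_s\to\dots\to Y_1\to Y_0=\operatorname{Spec}k$. We normalize Hirzebruch's genus $\chi_q\colon K_0(\Var_k)\to\ZZ[q]$ by $\chi_q(\Aff^1)=q$, so that $\chi_1$ is the Euler characteristic.

\begin{thm}[Genus of a tower]\label{t.genus}
One can attach to each tower a polynomial $\chi_\bq(Y_\bullet)\in\ZZ[q_1,\dots,q_s]$, equal to $\chi_{q_1}(Y_1)$ if $s=1$, with the following properties.
\begin{enumerate}[\rm(a)]
\item It is additive in $Y_s$.
\item It is multiplicative for floorwise products of towers.
\item Let $Y_\bullet\to Y'_\bullet$ be the identity on the top floor. If each $Y_j\to Y'_j$ has finite fibres on the image of $Y_s$, the two genera agree.
\item Setting $q_j=q_{j+1}$ gives the genus of the tower without $Y_j$.
\item The degree in $q_j$ is at most the largest dimension of a fibre of $Y_j\to Y_{j-1}$.
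\end{enumerate}
\end{thm}

\begin{defn}\label{d.G}
Let $G_N(X)\in\ZZ[q_a,\dots,q_{N-1}]$ be the genus of the tower
\[
E\to J_N\to J_{N-1}\to\dots\to J_a,
\]
where $J_{j+1}\to J_j$ carries the variable $q_j$ and the variable of $E\to J_N$ is set to $1$.
\end{defn}

By (a) and (b), $G_N(X)$ depends only on $\cS_N(X)$ and is additive in $X$. By (c) and (b), it does not depend on $a$.

\begin{prop}[Weyl's principle]\label{p.invariance}
Congruent bounded figures have the same polynomials $G_N$.
\end{prop}

\begin{proof}
It suffices to compare $X$ with the graph $X'$ of a congruence $f$ from $X$ to a bounded figure. Let $E'\to J'_N$ be given by Lemma~\ref{l.relative} for $X'$, and let $C_j$ be its image in $J'_j$.

Consider an unramified point $(x,f(x))$, defined over $k'(\!(t)\!)$. Let $D$ be a $k$-derivation of $k'$ that kills the coefficients of $x$ of order less than $j$. Extend it coefficientwise to a $K$-derivation of $k'(\!(t)\!)$, and then to $\UU$. We have $|D(x)|\le\LL^{-j}$, so $|D(f(x))|\le\LL^{-j}$ by Lemma~\ref{l.der}. Thus $D$ kills the coefficients of $f(x)$ of order less than $j$. In characteristic $0$, this means that they are algebraic over those of $x$. Since $C_j$ is constructible, $C_j\to J_j$ has finite fibres. By Theorem~\ref{t.genus}(c), $G_N(X')$ is the genus of $E'\to J_N\to\dots\to J_a$.

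It remains to see that $E'\to J_N$ represents $\cS_N(X)$. Let $b\in J_N$, and identify $X_b$ with the corresponding part of $X'$. Finitely many points $c\in C_N$ lie over $b$, and each $k(c)$ is finite over $k(b)$. The union of the conjugates of $X'_c$ is defined over $k(b)(\!(t)\!)$. Its Serre invariant is $\cS(X'_c)$ regarded over $k(b)$, as one sees by adjoining a primitive element of $k(c)/k(b)$ to the coordinates of a pattern. The complement of these unions in $X_b$ has no unramified point. So $\cS(X_b)=\sum_c[E'_c]=[E'_b]$.
\end{proof}

\section{The curvature measure}\label{s.kappa}

\begin{notn}
A \emph{polyradius} is a sequence $\rho_1\ge\rho_2\ge\cdots$ in $\LL^\ZZ\cup\{0\}$ with finitely many non-zero terms. We put
\[
d_j(\rho)=\#\{i;\ \rho_i\ge\LL^{-j}\}.
\]
The polyradii with $\rho_1\le\LL^{-a}$ and $\rho_{n+1}=0$ form a profinite set $\cP$. It is the limit of its finite quotients $\cP_N$, which record $(d_j)_{j<N}$. A \emph{measure} is a finitely additive $\ZZ$-valued function on the clopen subsets of such a $\cP$. Continuous functions $\cP\to\ZZ(\!(\LL^{-1})\!)$ can be integrated against it. The \emph{convolution} of two measures is the image of their product under merging of sequences.
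\end{notn}

\begin{thm}\label{t.kappa}
For each bounded figure $X$ there is a unique measure $\kappa_X$ such that, for all $N\ge a$,
\begin{equation}\label{eq.kappa}
G_N(X)=\int\prod_{j<N}q_j^{d_j(\rho)}\dd\kappa_X(\rho).
\end{equation}
It has the following properties.
\begin{enumerate}[\rm(1)]
\item It is additive in $X$ and invariant under congruence.
\item $\kappa_{X\times Y}=\kappa_X*\kappa_Y$.
\item For $c\in K^\times$, $\kappa_{cX}$ is the image of $\kappa_X$ under $\rho\mapsto|c|\rho$.
\item For $X=\prod_it^{a_i}\cO$, it is the Dirac mass at the polyradius of $X$.
\item Its total mass is $\chi(\cS(X))$.
\item If $\dim X\le d$, it is carried by $\{\rho_{d+1}=0\}$, and
\[
\int\rho_1\cdots\rho_d\dd\kappa_X=\chi_\LL(\mu_d(X)).
\]
\end{enumerate}
\end{thm}

Here $\mu_d$ is the $d$-dimensional motivic volume of \cite{CL}, taken with algebraically closed residue fields and with $\mu_1(\cO)=1$.

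\begin{proof}
Formula \eqref{eq.kappa} prescribes the image of $\kappa_X$ in each $\cP_N$, which gives uniqueness. By Propositions~\ref{p.exist} and~\ref{p.invariance} and additivity, it suffices to prove existence for $X=\cB(W)$, with $W$ strict of constant rank $d$. This figure is bounded, since the radii of a tile are at most the diameter of the tiled figure.

\medskip
{\bf Step 1.} We compute $\cS_N(X)$. For $\gamma\in\ZZ^m$, let $E_\gamma$ be the product of $W_\gamma$ and the affine space with coordinates $c_{ij}$, for $i\le d$ and $\gamma_i<j<N$. Map it to $J_N$ by
\[
b_i=\bar w_it^{\gamma_i}+\sum_jc_{ij}t^j\bmod t^N.
\]
Add the hyperplanes $\gamma_i=j$, for $i\le d$ and $a\le j<N$, to the arrangement of Remark~\ref{r.faces}. If $\gamma$ is not a vertex, $W_\gamma$ is stable under a one-dimensional subtorus that fixes the coordinates $\bar w_i$ with $i\le d$ and $\gamma_i<N$. Thus all but finitely many $[E_\gamma]$ vanish in $K_0(\Var/J_N)/(\LL-1)$.

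For $b\in J_N$, the figure $X_b$ is a product. It has one closed disc for each $i$ with $b_i\ne0$. The remaining factor is the realization, in the other coordinates, of the set of $w\in W$ with $w_i=\rv(\tilde b_i)$ when $b_i\neq0$ and $\val(w_i)\ge N$ when $b_i=0$. Hence $\cS(X_b)=\sum_\gamma[(E_\gamma)_b]$, and $\cS_N(X)=\sum_\gamma[E_\gamma]$.

\medskip
{\bf Step 2.} We compute the genus of $E_\gamma$. Put $n_j=\#\{i\le d;\ \gamma_i=j\}$. Let $T_j$ be the torus with coordinates $\bar w_i$, for $i\le d$ and $\gamma_i<j$. Consider the tower of projections $T_{j+1}\to T_j$, with variables $q_j$, and with $W_\gamma$ in place of the last floor $\Gm^d$. The map $W_\gamma\to\Gm^d$ has finite fibres. By Theorem~\ref{t.genus}(e), the genus of this tower has the form
\[
P_\gamma=\sum_{0\le l_j\le n_j}c_{\gamma,l}\prod_jq_j^{l_j},\qquad c_{\gamma,l}\in\ZZ.
\]
Let $\rho(\gamma,l)$ be the polyradius to which each $j$ contributes $l_j$ terms $\LL^{-j}$ and $n_j-l_j$ terms $\LL^{-j-1}$. Put
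\[
\kappa_\gamma=\sum_lc_{\gamma,l}\,\delta_{\rho(\gamma,l)}.
\]
By (b), (c) and (d) of Theorem~\ref{t.genus}, the contribution of $E_\gamma$ to $G_N(X)$ is
\[
P_\gamma\big|_{q_j=1\ (j\ge N)}\cdot\prod_{j<N}q_j^{\#\{i\le d;\ \gamma_i<j\}}
=\int\prod_{j<N}q_j^{d_j(\rho)}\dd\kappa_\gamma(\rho).
\]
The equality holds because $d_j(\rho(\gamma,l))=l_j+\#\{i\le d;\ \gamma_i<j\}$. By Step~1, all but finitely many $\kappa_\gamma$ therefore have image $0$ in $\cP_N$. So
\begin{equation}\label{eq.sum}
\kappa_X=\sum_\gamma\kappa_\gamma
\end{equation}
is a measure, and it satisfies \eqref{eq.kappa}.

\medskip
{\bf Step 3.} We check the properties. Property (1) holds for the $G_N$. For (2), use the product pattern and $P_{(\gamma,\gamma')}=P_\gamma P_{\gamma'}$. For (3), multiplication by a unit is an isometry, and multiplication by $t$ shifts the variables $q_j$. Property (4) follows from (2) and $G_N(t^a\cO)=\prod_{a\le j<N}q_j$. Property (5) is \eqref{eq.kappa} for $N=a$.

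For (6), only tiles of rank $d$ contribute to the integral. For these, Theorem~\ref{t.genus}(d) gives
\[
\int\rho_1\cdots\rho_d\dd\kappa_\gamma=\chi_\LL(W_\gamma)\,\LL^{-d-\gamma_1-\dots-\gamma_d}.
\]
The sum over $\gamma$ is $\chi_\LL(\mu_d(\cB(W)))$. Congruences preserve $\mu_d$, by Lemma~\ref{l.der} and the change of variables formula.
\end{proof}

\begin{ex}
By (1) and (4), the classes of the discs $t^a\cO$, $a\in\ZZ$, are algebraically independent in the Grothendieck ring of bounded figures up to congruence. Thus $\kappa$ plays the role of a Dehn invariant. It also shows that flags cannot be omitted from Theorem~\ref{t.main}. Both $\cO^\times\times t\cO$ and $\cO\times t\cO^\times$ are families of boxes of radii $(1,\LL^{-1})$ indexed by $\Gm\times\Aff^1$. Their measures are
\[
\delta_{(1,\LL^{-1})}-\delta_{(\LL^{-1},\LL^{-1})}\quad\text{and}\quad\delta_{(1,\LL^{-1})}-\delta_{(1,\LL^{-2})}.
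\]
\end{ex}

\section{Lipschitz--Killing curvatures and the tube formula}\label{s.LK}

In this section $X\subseteq\UU^n$ is a bounded semialgebraic set over $K$.

\begin{defn}
The \emph{$i$th Lipschitz--Killing curvature} of $X$ is
\[
\Lambda_i(X)=\int e_i(\rho)\dd\kappa_X(\rho).
\]
\end{defn}

\begin{thm}\label{t.LK}
The curvatures lie in $\ZZ[\LL^{\pm1},(1-\LL^{-j})^{-1}_{j>0}]$ and have the following properties.
\begin{enumerate}[\rm(1)]
\item They are additive and invariant under congruence.
\item $\Lambda_i(cX)=|c|^i\Lambda_i(X)$ and $\Lambda_i(X\times Y)=\sum_j\Lambda_j(X)\Lambda_{i-j}(Y)$.
\item $\Lambda_0(X)=\chi(\cS(X))$. If $\dim X=d$, then $\Lambda_d(X)=\chi_\LL(\mu_d(X))$ and $\Lambda_i(X)=0$ for $i>d$.
\item On a polydisc $\prod_jt^{a_j}\cO$ of polyradius $\rho$, one has $\Lambda_i=e_i(\rho)$.
\item They are continuous: if $X,Y\subseteq\cO^n$ and $\cS_N(X)=\cS_N(Y)$, then $\Lambda_i(X)-\Lambda_i(Y)$ has degree at most $-N$.
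\end{enumerate}
\end{thm}

\begin{proof}
Properties (1)--(4) follow from Theorem~\ref{t.kappa}. In (5), the two measures agree on $\cP_N$, and $e_i$ factors through $\cP_N$ up to terms of degree at most $-N$.

For rationality, use \eqref{eq.sum} and add the hyperplanes $\gamma_j=\gamma_{j'}$ to the arrangement. On each face, $W_\gamma$ and the ordering of the $\gamma_j$ are constant. So $\int e_i\dd\kappa_\gamma$ is a fixed $\ZZ[\LL^{-1}]$-linear combination of the functions $\LL^{-\sum_{j\in I}\gamma_j}$, with $I\subseteq\{1,\dots,d\}$. The integer points of the face are a finite disjoint union of sets $\gamma^0+\NN v_1+\dots+\NN v_p$ with independent $v_l$. On such a set, since $\gamma_1,\dots,\gamma_d\ge a$, our function takes the form
\[
\nu\in\NN^p\longmapsto\sum_{\alpha}c_\alpha\LL^{-\alpha\cdot\nu},
\]
with distinct $\alpha\in\NN^p$ and non-zero $c_\alpha\in\ZZ[\LL^{\pm1}]$. It tends to $0$ at infinity, because \eqref{eq.sum} converges. Let $\nu_l\to\infty$ with the other coordinates fixed. The terms with $\alpha_l=0$ then sum to zero identically, so there are none, by linear independence of characters. Hence all $\alpha_l$ are positive, and we sum geometric series.
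\end{proof}

\begin{defn}\label{d.volume}
Let $\varepsilon$ be an indeterminate. The \emph{deformed modified volume} of the tube of radius $\LL^{-N}$ around $X$ is
\[
\cV^\varepsilon_N(X)=(\LL^{-N}+\varepsilon)^n\,G_N(X),\quad\text{evaluated at}\quad q_j=\frac{\LL^{-j}+\varepsilon}{\LL^{-j-1}+\varepsilon}.
\]
The \emph{modified volume} is $\cV_N(X)=\cV^0_N(X)$.
\end{defn}

\begin{rem}
By Theorem~\ref{t.genus}(d), $\cV_N(X)=\LL^{-nN}\chi_{\LL,1}(E\to J_N)$. This is our motivic reading of the left side of \eqref{eq.real}: balls are counted with the volume, and their intersections with $X$ with the Euler characteristic. If $\cS(X_b)$ equals an integer $m_\alpha$ on each piece $C_\alpha$ of a constructible partition of $J_N$, then $\cV_N(X)=\LL^{-nN}\sum m_\alpha\chi_\LL(C_\alpha)$. As usual in motivic integration, a finite cover of $C_\alpha$ contributes its own class rather than a multiple of $[C_\alpha]$. The deformation gives mass $(\rho+\varepsilon)^n$ to each ball of radius $\rho\ge\LL^{-N}$.
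\end{rem}

\begin{thm}[Motivic Weyl--Steiner formula]\label{t.weyl}
For all $N\ge a$,
\[
\cV^\varepsilon_N(X)=\int\prod_{i=1}^n\bigl(\max(\rho_i,\LL^{-N})+\varepsilon\bigr)\dd\kappa_X(\rho).
\]
In particular, $\LL^{nN}\cV_N(X)$ depends only on the congruence class of $X$, and
\[
\lim_{N\to\infty}\cV_N^\varepsilon(X)=\sum_{i=0}^n\Lambda_i(X)\,\varepsilon^{n-i}.
\]
\end{thm}

\begin{proof}
In \eqref{eq.kappa}, a term $\rho_i=\LL^{-l}$ with $l<N$ contributes the factor
\[
\prod_{l\le j<N}q_j=\frac{\rho_i+\varepsilon}{\LL^{-N}+\varepsilon}.
\]
The other terms contribute $1$. This proves the formula. The integrand converges uniformly to $\prod_i(\rho_i+\varepsilon)$.
\end{proof}

\begin{ex}
Let $V$ be a smooth closed subvariety of $\Aff^n_k$ of pure dimension $d$, and let $X=V(\cO)$. Then $E$ is a jet scheme of $V$, and $G_N(X)=\chi_{q_0}(V)\prod_{0<j<N}q_j^d$. Hence
\[
\sum_i\Lambda_i(X)\,\varepsilon^{d-i}=(\LL^{-1}+\varepsilon)^d\,\chi_q(V),\qquad q=\frac{1+\varepsilon}{\LL^{-1}+\varepsilon}.
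\]
\end{ex}

\begin{ex}
For the horn $X=\{|x|\le1,\ |y|\le|x|^p\}$, with $p\ge1$ an integer, one has
\[
\kappa_X=\delta_{(0,0)}+\sum_{j\ge0}\bigl(\delta_{(\LL^{-j})}-\delta_{(\LL^{-j-1})}\bigr)*\delta_{(\LL^{-pj})}.
\]
So $\Lambda_0=1$, $\Lambda_1=1$ is the length of the axis, and $\Lambda_2=(1-\LL^{-1})/(1-\LL^{-p-1})$.
\end{ex}

We finally explain why \eqref{eq.real} and \eqref{eq.crofton} cannot be transferred literally.

\begin{prop}\label{p.nogo}
Form the integrals in \eqref{eq.real} and \eqref{eq.crofton} with the motivic measure and the integer-valued Euler characteristic of Hrushovski and Kazhdan. The first is in general not a polynomial in the radius. The second is not invariant under isometries, and is not determined by the values of the first.
\end{prop}

\begin{proof}
For $X=\cO$ and radius $r$, the first integral is $\max(1,r)$. Now fix $\eta\in\LL^\ZZ$ with $\eta<1$, and put
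\[
X_0=\{|x|\le1,\ |y|\le\eta\},\qquad X_1=\{|x|\le1,\ |y-x^2|\le\eta\}.
\]
The map $(x,y)\mapsto(x,y+x^2)$ is a measure-preserving isometry of $\cO^2$ taking $X_0$ to $X_1$. So the first integrals agree for every radius.

A line $x=my+c$ with $|m|<1$ meets each set in one disc if $|c|\le1$, and misses both otherwise. On the remaining lines $y=mx+c$, with $m\in\cO$, the invariant measure is a multiple of $\mathrm dm\dd c$. For $X_0$ they contribute
\[
\int_\cO\max(|m|,\eta)\dd m=\frac{\LL+\eta^2}{\LL+1}.
\]
Such a line meets $X_1$ in one disc if $|c+m^2/4|\le\eta$, in two discs if $\eta<|c+m^2/4|\le1$, and not at all otherwise. The contribution is $2-\eta$, which is different.
\end{proof}

\section{Appendix: The genus of a tower}\label{s.towers}

We prove Theorem~\ref{t.genus}. For a tower of smooth proper maps, the genus is an Euler characteristic of exterior powers of relative cotangent bundles. The point is to extend it additively. Related one-variable formulas for fibrations appear in \cite{CLMS}.

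A \emph{log variety} $V$ is a proper, log smooth, fine and saturated log scheme over $k$ \cite{Kat}, that is, a proper toroidal embedding $V^\circ\subseteq V$. It may be disconnected. Differentials are logarithmic and fibre products are saturated. A morphism of varieties is a \emph{decomposition} if it is bijective on geometric points. A \emph{refinement} is a morphism of log varieties $V'\to V$ such that $V'^\circ\to V^\circ$ is a decomposition. Refinements are stable under composition and under pull-back by log smooth maps. We put $\lambda_q(\mathcal E)=\sum_p(-q)^p[\wedge^p\mathcal E]$.

We use two known results. The first is weak toroidalization \cite[Theorem 1.1]{ADK}. A dominant morphism of proper integral varieties becomes a log smooth morphism of log varieties after modifications, and the interior of the source can be taken to be a dense open subset of any given dense open set.

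The second is the motivic Chern class $\mC_q\colon K_0(\Var/V)\to G_0(V)[q]$ of \cite{BSY}. It commutes with proper push-forward and exterior products. It sends the complement of a strict normal crossings divisor $D$ in a smooth variety to $\lambda_q(\Omega^1(\log D))\cdot[\mathcal O(-D)]$. Put $o(V)=\mC_0(V^\circ\to V)$. A toroidal resolution of $V$ is log \'etale, so the projection formula gives
\begin{equation}\label{eq.mC}
\mC_q(V^\circ\to V)=\lambda_q(\Omega_V)\cdot o(V).
\end{equation}

\begin{lem}\label{l.refine}
Let $B,V$ be log varieties and let $Y$ be a variety mapping to $B^\circ$ and to $V^\circ$. There are a refinement $B'\to B$, a log smooth $Z\to B'$ and a decomposition $Z^\circ\to Y$ over $B^\circ$, such that $Z^\circ\to V^\circ$ extends to $Z\to V$.
\end{lem}

\begin{proof}
We may assume $B$ connected, and argue by induction on $\dim B$. Take a component of $Y$ dominating $B$ and a dense open subset of it missing the other components. Compactify this subset so that the maps to $B$ and $V$ extend. Weak toroidalization gives a log smooth $Z_1\to B_1$ with $Z_1^\circ$ open in $Y$. Remove $Z_1^\circ$ from $Y$ and repeat, until the rest does not dominate $B$.

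Choose a log variety $B_*$ mapping birationally to $B$ and to all $B_i$, whose interior is open in each of their interiors and misses the image of the rest. The varieties $Z_i\times_{B_i}B_*$ solve the problem over $B_*^\circ$. By resolution of singularities, $B^\circ\setminus B_*^\circ$ is decomposed by the interior of a log variety of smaller dimension mapping to $B$. Apply the induction hypothesis there.
\end{proof}

\begin{lem}\label{l.divide}
If $\pi\colon V'\to V$ is a refinement, then $\pi_*o(V')=o(V)$. Suppose moreover that $V\to Z\to B$ are log smooth and $V'=V\times_ZZ'$, where $Z'\to Z$ is a refinement and $Z'$ is log smooth over $B$. Then
\[
\pi_*\bigl(\lambda_q(\Omega_{Z'/B})\cdot o(V')\bigr)=\lambda_q(\Omega_{Z/B})\cdot o(V).
\]
\end{lem}

\begin{proof}
In characteristic $0$, a decomposition is a piecewise isomorphism. So \eqref{eq.mC} gives $\pi_*(\lambda_q(\Omega_{V'})\,o(V'))=\lambda_q(\Omega_V)\,o(V)$. Setting $q=0$ proves the first claim. For the second, divide by $\lambda_q(\Omega_{V/Z})\lambda_q(\Omega_B)$. This class is invertible in $K^0(V)[\![q]\!]$ and pulls back to $\lambda_q(\Omega_{V'/Z'})\lambda_q(\Omega_B)$.
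\end{proof}

Let $Y_s\to\dots\to Y_1\to B^\circ$ be a tower over the interior of a log variety. A \emph{model} is a sequence of log smooth morphisms of log varieties $V_s\to\dots\to V_1\to V_0=B$, with compatible quasi-finite maps $V_j^\circ\to Y_j$, such that $V_s^\circ\to Y_s$ is a decomposition. With $p\colon V_s\to B$, put
\[
I(V_\bullet)=p_*\Bigl(\prod_{j=1}^s\lambda_{q_j}(\Omega_{V_j/V_{j-1}})\cdot o(V_s)\Bigr)\in G_0(B)[q_1,\dots,q_s].
\]
Lemma~\ref{l.divide} and the projection formula give two rules.
\begin{enumerate}[(R1)]
\item If the model is pulled back to a refinement of $B$, the new class pushes forward to the old one.
\item The class is unchanged if $V_1$ is replaced by a refinement that is log smooth over $B$, and the higher floors are pulled back.
\end{enumerate}

\begin{lem}\label{l.model}
Every tower has a model after pull-back to a refinement of $B$. Two models of a tower over the same $B$ have the same class $I$.
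\end{lem}

\begin{proof}
We argue by induction on $s$. For $s=1$, existence is Lemma~\ref{l.refine}, and \eqref{eq.mC} gives $\lambda_{q_1}(\Omega_B)\cdot I=\mC_{q_1}(Y_1\to B)$, which determines $I$.

Let $s\ge2$. Choose a log variety $Z$ over $B$ whose interior decomposes $Y_1$. By induction, after refining $Z$, the pull-back of $Y_s\to\dots\to Y_2$ has a model over $Z$. By Lemma~\ref{l.refine}, after refining $B$ and $Z$, we may assume that $Z\to B$ is log smooth. This gives a model.

Now let $V_\bullet,V'_\bullet$ be two models. Apply Lemma~\ref{l.refine} over $Z$ to $(V_1^\circ\sqcup V_1'^\circ)\times_{Y_1}Z^\circ$. After refining $Z$, we obtain refinements of $V_1$ and $V_1'$ that are log smooth over $Z$. They have relative dimension $0$, so they are log \'etale over $Z$. By Lemma~\ref{l.refine} again and (R1), we may also assume that $Z\to B$ is log smooth. By (R2), we may replace $V_1$ and $V'_1$ by these refinements.

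Replacing the first floor by $Z$ now changes none of the bundles $\Omega_{V_j/V_{j-1}}$ on the top floor. The higher floors are two models, over $Z$, of one tower of length $s-1$. By induction, they have the same class in $G_0(Z)[q_2,\dots,q_s]$. Multiply by $\lambda_{q_1}(\Omega_{Z/B})$ and push forward to $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.genus}]
Take $B=\operatorname{Spec}k$ and set $\chi_\bq(Y_\bullet)=I(V_\bullet)$ for any model. For $s=1$ this is $\chi_{q_1}(Y_1)$, by \eqref{eq.mC}. Disjoint unions and products of models are models, which gives (a) and (b).

Over $V_j^\circ$, the map $V_s\to V_j$ is proper and flat, and $V_s^\circ$ is dense in each fibre. So the image of $V_s^\circ$ is a union of components of $V_j^\circ$. Discard the other components. Then $V_j^\circ$ maps into the image of $Y_s$, and under the hypothesis of (c) we have a model of $Y'_\bullet$ as well.

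Omitting a floor of a model gives a model, and $\lambda_q$ is multiplicative in exact sequences. This gives (d). Finally, the rank of $\Omega_{V_j/V_{j-1}}$ is the relative dimension of $V_j^\circ\to V_{j-1}^\circ$, which gives (e) by quasi-finiteness.
\end{proof}

\end{document}
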